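\documentclass[12pt,twoside]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\hhat}{\hat{h}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\calZ}{{\mathcal Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\newtheorem*{thmA}{Theorem A}
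\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\title[Discriminants and gonality of small points]
{Discriminants and gonality of small points of polarized
dynamical systems over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37P30. Secondary: 11G50, 14H51, 37P55}
\keywords{canonical height, critical height, root discriminant, gonality}

\begin{document}

\begin{abstract}
Let $\phi$ be a polarized endomorphism of a normal projective variety of
any dimension over a function field $K$ of characteristic zero, and
suppose that its ramification divisor has positive canonical height. We
show that the preperiodic points whose fields of definition have
logarithmic root discriminant at most $\Delta$ all lie on one hypersurface
of degree $e^{O(\Delta)}$, and that those whose fields of definition have
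gonality at most $\gamma$ all lie on one hypersurface of degree
$\gamma^{O(1)}$. Both statements hold for points of small canonical height
as well, and in that form they are best possible apart from the implied
constants. We deduce a Northcott theorem, for every polarized
endomorphism, over infinite extensions of $K$ of bounded root
discriminant.
\end{abstract}

\maketitle

Let $k$ be an algebraically closed field of characteristic zero, and let
$K$ be the function field of a smooth projective curve $B$ over $k$. A
{\em polarized dynamical system} over $K$ consists of a geometrically
integral normal projective variety $X$ of dimension $N\geq 1$, a morphism
$\phi:X\to X$, and an ample line bundle $L$ with
$\phi^*L\cong L^{\otimes d}$ for some $d\geq 2$. Its canonical height
$\hhat:X(\Kbar)\to[0,\infty)$ satisfies $\hhat\circ\phi=d\,\hhat$ and
vanishes at every preperiodic point \cite{CS}. By a {\em hypersurface of
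degree $m$} we mean the zero set of a nonzero section of $L^{\otimes m}$
over $K$.

Benedetto \cite{Ben} proved that a non-isotrivial polynomial has only
finitely many $K$-rational points of canonical height zero. His theorem
was extended to rational functions by Baker \cite{Bak} (see also
\cite{DeM}), and to higher dimensions by Chatzidakis and Hrushovski
\cite{CH}, Gauthier and Vigny \cite{GV}, and Y.~Zhang \cite{YZ}. These
results say that, isotrivial phenomena aside, points of small height leave
every finite extension of $K$. One would like to know how complicated
their fields of definition must become. Two measures of complexity are
natural. One is the {\em gonality} $\gon(K')$ of a finite extension $K'/K$,
which is the least degree of a nonconstant element of $K'$. The other is
the {\em logarithmic root discriminant}
$$\delta(K')=\frac{1}{[K':K]}\sum_w (e_w-1),$$
where $w$ runs over the places of $K'$ and $e_w$ is the ramification index
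over $K$. It determines the genus, since
$2g_{K'}-2=[K':K](2g_K-2+\delta(K'))$. We write $\delta(x)=\delta(K(x))$
and
$$\calZ(\eps,\Delta)=\{x\in X(\Kbar):\ \hhat(x)\leq\eps,\
\delta(x)\leq\Delta\}.$$

A bound on $\delta$ does not bound the degree. If $S$ is a finite set of
places, then every finite subextension of the maximal extension $K_S$
unramified outside $S$ has $\delta\leq\#S$. For suitable $S$, the field
$K_S$ contains the coordinates of all torsion points of a given elliptic
curve, and hence all preperiodic points of the associated Latt\`es maps.
So non-isotriviality does not force $\delta$ to grow. The relevant
invariant is the {\em critical height} $\hhat(R)$, the canonical height of
the ramification divisor $R$ of $\phi$ (see Section~\ref{sect:heights}).
For $z^2+t$ over $k(t)$ it equals $1/2$. On $\PP^1$ it vanishes only for
isotrivial maps and flexible Latt\`es maps \cite{Bak,McM}. On $\PP^N$ with
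$k=\CC$, it is the mass of the bifurcation measure of the family of maps
defined by $\phi$; see \cite{GV}.

\begin{thmA}
Suppose that $\phi$ has positive critical height. Then there is a constant
$A$ such that, for every $\Delta\geq 1$, the set
$\calZ(e^{-A\Delta},\Delta)$ lies on a hypersurface of degree at most
$e^{A\Delta}$.
\end{thmA}

\begin{thmB}
Suppose that $\phi$ has positive critical height. Then there is a constant
$A$ such that, for every integer $\gamma\geq 2$, the set of all
$x\in X(\Kbar)$ with $\hhat(x)\leq\gamma^{-A}$ and $\gon(K(x))\leq\gamma$
lies on a hypersurface of degree at most $\gamma^A$.
\end{thmB}

To see what this says about one point, let $\omega(x)$ be the least degree
of a hypersurface containing $x$, and let
$\tau(x)=\min\{\omega(x),1/\hhat(x)\}$. Then, for some $c>0$ and whenever
$\tau(x)$ is large,
\begin{equation}
\label{eq:single}
\delta(x)\geq c\log\tau(x)
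\qquad\text{and}\qquad
\gon(K(x))\geq\tau(x)^c .
\end{equation}
Proposition~\ref{prop:sharp} shows that, for every $\phi$, only the value
of $c$ can be improved. For a map of $\PP^1$ that is neither isotrivial nor
flexible Latt\`es, it follows that the field of a preperiodic point of large
degree $D$ has genus of exact order $D\log D$ (Remark~\ref{rem:dimone}).
Also, all extensions of $K$ of gonality at most $\gamma$, taken together,
contain at most $\gamma^A$ preperiodic points.

Without any hypothesis on $\phi$, we obtain the following Northcott
theorem. It applies in particular to $X(K_S)$. We say that an irreducible
periodic subvariety of $X_{\Kbar}$ has critical height zero if it is a
point, or if the return map on its normalization has critical height zero.

\begin{thmC}
Let $(X,\phi,L)$ be any polarized dynamical system over $K$.
\begin{enumerate}
\item[a.] For every $\Delta$ there are $\eps>0$ and $n\geq 0$ such that
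$\phi^n(\calZ(\eps,\Delta))$ lies in a finite union of periodic
subvarieties of critical height zero. In particular, if no such subvariety
has positive dimension, then $\calZ(\eps,\Delta)$ is a finite set of
preperiodic points.
\item[b.] If $\phi$ has critical height zero, then there is a $\Delta$ for
which $\calZ(\eps,\Delta)$ is Zariski dense for every $\eps>0$.
\end{enumerate}
\end{thmC}

The closest earlier work is that of Ji and Xie \cite{JX}, who discovered
that bifurcation forces the genus and the gonality to grow. For
$X=\PP^N$, $k=\CC$, and a nonempty bifurcation locus, they prove that
$\delta(x)$ and $\gon(K(x))$ tend to infinity along generic sequences that
are small for the Moriwaki heights over a finitely generated field of
definition. Such sequences include preperiodic points and iterated
preimages. They also show that, when the bifurcation locus is empty,
$\delta$ is bounded along some generic sequence of preperiodic points; this
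gives Theorem~C.b for $\PP^N$. Their proof uses arithmetic equidistribution
and woven currents, and their theorems state no rate of growth. What is new
here is the correct order of growth, for all polarized systems, with
smallness measured by the geometric height alone. For the family $z^d+t$,
the genera of dynatomic curves were estimated by Morton \cite{Mor} and
their gonalities by Doyle and Poonen \cite{DP}. Abelian varieties have
critical height zero, and uniform bounds for their small points in terms of
gonality are due to Looper and Yap \cite{LY}. Our constants depend on
$\phi$, so we obtain no uniformity in the map, and we do not classify the
systems of critical height zero.

The proofs are algebraic. If $x\in\calZ(\eps,\Delta)$ and $\eps$ is small,
then the derivatives of $x,\phi(x),\dots,\phi^{\ell}(x)$ have joint height
$O(\Delta)$. On the other hand, by the chain rule, the earlier derivatives
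are expressed through the last one with poles along $\ell$ different
divisors, each of definite height. When $\ell$ is a large multiple of
$\Delta$, a dimension count turns this into a differential equation
satisfied by $x$. We repeat the count until no derivatives are left.
Bounding the height of a derivative by a discriminant is a classical
device; see for example \cite{Voj}. We also use a basis of sections
introduced by Looper \cite{Loo}, and the argument of Jouanolou \cite{Jou}
and Ghys \cite{Ghy} on invariant hypersurfaces of Pfaff equations.

Sections~\ref{sect:nota} and~\ref{sect:heights} fix notation for function
fields and canonical heights. Section~\ref{sect:systems} introduces the
differential systems. Section~\ref{sect:lem} contains the counting lemmas,
and the theorems are proved in Section~\ref{sect:pfs}.

\section{Background on Function Fields}
\label{sect:nota}

\subsection{Places and coordinates}
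For a place $w$ of a finite extension $K'/K$, put $|a|_w=\exp(-\ord_w a)$,
and let $\|\cdot\|_w$ be the maximum norm on tuples. The height of a point
$y$ of projective space over $K'$ is
$h(y)=[K':K]^{-1}\sum_w\log\|y\|_w$.

We may enlarge $k$, because vanishing on a Galois-stable subset of
$X(\Kbar)$ is a linear condition over $K$. So we assume that $k$ is
uncountable. We may also replace $L$ by a power. So we assume that $L$
embeds $X$ in $\PP^M$ with homogeneous coordinate ring
$\calR=\bigoplus\calR_m$, where $\calR_m=H^0(X,L^{\otimes m})$. After a
$k$-linear change of the coordinates $z_0,\dots,z_M$, the form $z_0$
vanishes on none of the countably many components of the divisors
$\phi^{-i}(\phi^j(R))$. We use the following notation.
\begin{tabbing}
\hspace{0.3in} \= $\rho(m)$ \hspace{0.2in} \= $\dim_K\calR_m$ \\
\> $U$ \> the affine variety $X\cap\{z_0\neq0\}\subseteq\Aff^M$, on which
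we set $z_0=1$ \\
\> $F$ \> the field $K(X)$, with transcendence basis $z_1,\dots,z_N$ over
$K$ \\
\> $\Phi$ \> a lift of $\phi$ to the cone over $X$, given by forms of
degree $d$.
\end{tabbing}
The letter $C$ denotes a positive constant that may change from line to
line. It depends only on these choices, unless we say otherwise.

On the cone over $X$, let
$G_w(y)=\lim_j d^{-j}\log\|\Phi^j(y)\|_w$. Then $G_w\circ\Phi=d\,G_w$, and
there is an effective divisor $E$ on $B$ such that
\begin{equation}
\label{eq:green}
\bigl|G_w(y)-\log\|y\|_w\bigr|\leq E_w ,
\end{equation}
where $E_w$ is the multiplicity at $w$ of the pullback of $E$. Enlarging
$E$, we assume that it is the polar divisor of a nonconstant $t\in K$ and
that it bounds the poles of the coefficients of $\Phi$. Put
$$\kappa=\deg E,\qquad \calO_\lambda=H^0(B,\lambda E),\qquad
\calO=\textstyle\bigcup_\lambda\calO_\lambda .$$
Thus $\dim_k\calO_\lambda\geq\kappa\lambda-g_K$ for integers
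$\lambda\geq0$.

\subsection{Derivatives}
Let $\partial=d/dt$, acting on $\Kbar$. Its field of constants is $k$. For
a place $w$ of $K'$, put $\theta_w=\max\{0,\ord_w dt\}$. The
Riemann--Hurwitz formula gives
\begin{equation}
\label{eq:theta}
\sum_w\theta_w\leq[K':K]\,(\delta(K')+C).
\end{equation}
If $|a|_w\leq1$, then $\log|\partial a|_w\leq\theta_w$. Scaling a tuple $y$
by an element of $K'$ multiplies $y_0\partial y_a-y_a\partial y_0$ by the
square of that element. Hence
\begin{equation}
\label{eq:wronsk}
\log|y_0\partial y_a-y_a\partial y_0|_w\leq2\log\|y\|_w+\theta_w .
\end{equation}

\subsection{Sizes}
\label{ssect:size}
A polynomial has {\em size} at most $s$ if it has degree at most $s$ and
coefficients in $\calO_s$. A rational function has size at most $s$ if it
is a quotient of two such polynomials. Fix an embedding of $\Spec\calO$ in
an affine space over $k$. The size of a closed subset of $\Aff^n_K$ is the
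sum of the degrees of the components of its closure in
$\Spec\calO\times\Aff^n_k$.

We use the following standard consequences of B\'ezout's theorem freely.
The size of an intersection is at most the product of the sizes.
Coordinate projections do not increase size. A proper closed subset of $U$
of size $s$ is contained in the zero set of a polynomial of size at most
$Cs$ that is nonzero on $U$. Finally, the size of an element of $F$ is
comparable to one plus the degree of its polar divisor on any fixed normal
projective model of $F/k$.

\section{Canonical Heights and the Ramification Divisor}
\label{sect:heights}

For $x\in U(K')$, write $G_w(x)=G_w(1,x)$. Then
$\sum_wG_w(x)=[K':K]\,\hhat(x)$.

For an effective Weil divisor $W$ on $X$, let $h(W)\geq0$ be the
intersection number of $N$ hyperplane classes of $\PP^M$ with the closure
of $W$ in $B\times\PP^M$. The canonical height of $W$ is
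$\hhat(W)=\lim_i d^{-iN}h(\phi^i_*W)$. It is additive and nonnegative, and
it satisfies
\begin{equation}
\label{eq:divht}
\hhat(\phi_*W)=d^N\hhat(W),\qquad |\hhat(W)-h(W)|\leq C\deg W;
\end{equation}
see \cite{Zha,Gub}. We also have $\deg\phi_*W=d^{N-1}\deg W$.

Suppose that $\hhat(R)>0$. On prime divisors, $\phi$ multiplies the ratio
$\hhat/\deg$ by $d$. So a prime divisor of positive height is not
preperiodic, and all its images have positive height. Among the components
of $R$ of positive height, we may therefore fix one, $V$, such that
\begin{equation}
\label{eq:last}
\text{none of the divisors $V_i=\phi^i(V)$, $i\geq1$, is a component of
$R$.}
\end{equation}
The $V_i$ are distinct, and \eqref{eq:divht} gives
\begin{equation}
\label{eq:Vi}
d^i/C-C\leq h(V_i),\qquad h(V_i)+\deg V_i\leq Cd^{iN}.
\end{equation}

Let $W_j$ be the reduced divisor $\phi^{-j}(V)$. The forward orbit of a
component of $W_j$ contains each component of $R$ at most once. Hence the
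multiplicities of $\phi^{j*}V$ are bounded independently of $j$. Since
$\phi^j_*\phi^{j*}V=d^{jN}V$, we conclude from \eqref{eq:divht} that
\begin{equation}
\label{eq:Wj}
h(\phi^s_*W_j)\geq d^{sN}/C\qquad\text{whenever } s-j\geq C.
\end{equation}

\section{Differential Systems}
\label{sect:systems}

Let $u=(u_1,\dots,u_M)$ be new variables. For $P\in K[z]$, put
$$\partial P=P^{\partial}+\sum_a\frac{\partial P}{\partial z_a}u_a,$$
where $P^\partial$ is obtained by differentiating the coefficients. Over
the smooth locus of $U$, the equations $\partial P=0$, for $P$ vanishing on
$U$, define a bundle of $N$-dimensional affine spaces. Let
$J\subseteq U\times\Aff^M$ be its closure. Each smooth point
$x\in U(\Kbar)$ gives a point $\nabla x=(x,\partial x)$ of $J$. Each
$g\in F$ gives a rational function $\partial g$ on $J$, and
$(\partial g)(\nabla x)=\partial(g(x))$ if $g$ is regular at $x$. The rule
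$dg\mapsto\partial g$ identifies $\Omega_{F/k}$ with the space of
affine-linear functions on the generic fiber of $J\to U$. It sends $dt$
to $1$.

For $j\geq0$, let $q_j\in\calR_{d^j}$ be the $0$-th coordinate of $\Phi^j$,
and put
$$z^{(j)}_a=z_a\circ\phi^j,\qquad u^{(j)}_a=\partial z^{(j)}_a.$$
These functions have size at most $Cd^j$, and $q_j^2u^{(j)}_a$ is a
polynomial of degree at most one in $u$. The rational map
$(z^{(j)},u^{(j)}):J\dashrightarrow J$ sends $\nabla x$ to
$\nabla\phi^j(x)$.

Fix a nonempty principal open set of $U$ that is smooth and that $\phi$
maps to $U$ by an \'etale morphism. Call $x$ {\em $j$-regular} if
$x,\phi(x),\dots,\phi^{j}(x)$ lie in this open set. The other points of $U$
are zeros of a nonzero polynomial function of size at most $Cd^j$. Over the
$j$-regular locus, the map above identifies $J$ with its own pullback under
$\phi^j$.

\begin{defin}
A {\em system} is an irreducible closed $K$-subvariety $Y\subseteq J$ that
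dominates $U$. Its {\em rank} and {\em degree} are the dimension and the
degree of its generic fiber in $\Aff^M_F$. We write $\phi^{j*}Y$ for the
closure of the preimage of $Y$ over the $j$-regular locus.
\end{defin}

The generic fiber of $\phi^{j*}Y$ is obtained from that of $Y$ by the field
extension $\phi^{j*}:F\to F$ and an affine change of coordinates. So
$\phi^{j*}Y$ is a union of systems of the same rank as $Y$, whose degrees
add up to the degree of $Y$. For $j\geq1$, its size is at most $e^{Cj}$
times that of $Y$.

\begin{defin}
Let $Y$ be a system, and let $\Sigma$ be a set of points $x\in U(\Kbar)$
with $\nabla x\in Y$. A function $f\in K(Y)$ has {\em type
$(m,n,\lambda)$} on $\Sigma$ if, for every $x\in\Sigma$, it is regular at
$\nabla x$ and
$$\log|f(\nabla x)|_w\leq mG_w(x)+n\theta_w+\lambda E_w$$
for every place $w$ of $K(x)$.
\end{defin}

The functions of a given type form a $k$-vector space, types add under
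multiplication, and $n$ and $\lambda$ may always be increased. Elements of
$\calO_\lambda$ have type $(0,0,\lambda)$. Applying \eqref{eq:green} and
\eqref{eq:wronsk} to $y=\Phi^j(1,x)$, we see that on any $\Sigma$,
\begin{equation}
\label{eq:types}
\begin{aligned}
&q_j\text{ and }q_jz^{(j)}_a\text{ have type }(d^j,0,1),\\
&q_j^2\text{ and }q_j^2u^{(j)}_a\text{ have type }(2d^j,1,2).
\end{aligned}
\end{equation}
In particular $1=q_0$ has type $(1,0,1)$. So $m$ may be increased too, if
$\lambda$ is increased by the same amount.

\section{Some lemmas}
\label{sect:lem}

The first lemma is a form of Siegel's lemma.

\begin{lemma}
\label{lem:siegel}
Let $S$ be a finite-dimensional $k$-subspace of a $K$-vector space, let
$\rho=\dim_KKS$, and let $\mu\geq0$. Consider any family of $K$-linear maps
$\iota:KS\to K'$, to varying finite extensions $K'$ of $K$, each satisfying
$$\sum_w\max_{f\in S}\log|\iota(f)|_w\leq\mu\,[K':K].$$
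Then the common kernel of these maps in $S$ has codimension at most
$\rho(\mu+1)$.
\end{lemma}

\begin{proof}
Choose a $K$-basis $f_1,\dots,f_\rho\in S$ of $KS$, and write
$f=\sum a_i(f)f_i$. Choose a place $v$ of $K$ at which $a_i(f)$ is regular
for all $i$ and all $f\in S$. The $f\in S$ with $\ord_va_i(f)>\mu$ for all
$i$ form a subspace of codimension at most $\rho(\mu+1)$. For such $f$ and
for $w\mid v$, the quantity $\log|\iota(f)|_w$ falls short of its maximum
over $S$ by more than $\mu e_w$. Hence $\sum_w\log|\iota(f)|_w<0$, and
$\iota(f)=0$ by the product formula.
\end{proof}

The next construction is that of Looper \cite[\S2.2]{Loo}.

\begin{lemma}
\label{lem:basis}
For $m\geq1$, the space $\calR_m$ has a $K$-basis whose elements have type
$(m,0,C\log2m)$ and size at most $Cm$.
\end{lemma}

\begin{proof}
The ring $\calR$ is generated as a module over $\Phi^*\calR$ by finitely
many monomials. By induction on $m$, the space $\calR_m$ is spanned by
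products $\prod_{0\leq j\leq\log_dm}b_j\circ\Phi^j$, where each $b_j$ is
one of these monomials or $1$. Now apply \eqref{eq:types}.
\end{proof}

\begin{lemma}
\label{lem:disc}
Let $D=[K':K]$. Suppose that a finite set $S\subseteq K'$ spans a
$K$-subspace of dimension greater than $D/2$, and that
$\sum_w\max_{f\in S}\log|f|_w\leq\mu D$. Then $\delta(K')\leq4\mu$.
\end{lemma}

\begin{proof}
For $a\in K'^\times$, the subspaces $KS$ and $aKS$ are too large to be
orthogonal for the trace form. So the products of two elements of $S$ span
$K'$. The discriminant of a basis of such products has order at least
$\sum_{w\mid v}(e_w-1-4\max_{f\in S}\log|f|_w)$ at each place $v$ of $K$.
These orders add up to zero.
\end{proof}

\begin{lemma}
\label{lem:family}
Given $b$ and $n$, there is a constant $C_{b,n}$ with the following
property. For every system $Y$ of rank $r$, degree at most $b$, and size at
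most $\Lambda$, there is a nonzero polynomial function $Q$ on $U$, of size
at most $C_{b,n}\Lambda$, such that over $\{Q\neq0\}$:
\begin{enumerate}
\item[a.] $Y$ is flat, with nonempty reduced fibers of pure dimension $r$.
\item[b.] For each $i\leq n$, some set $\calB_i$ of monomials in $u$ of
degree at most $i$ restricts, on every fiber, to a basis of the polynomial
functions of degree at most $i$. On $Y$, every monomial of degree at most
$i$ is a combination of $\calB_i$ with coefficients $P/Q$, where the
polynomials $P$ have size at most $C_{b,n}\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The reduced subvarieties of $\Aff^M$ of pure dimension $r$ and degree at
most $b$ are parametrized by a constructible subset of finitely many Chow
varieties over $k$. By generic flatness, generic reducedness, and
Noetherian induction, this set is a finite union of locally closed affine
varieties $T$ over each of which the universal subvariety satisfies (a) and
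has bases $\calB_i$. The coefficients in (b) are then finitely many regular
functions on $T$.

The generic fiber of $Y$ is an $F$-point of some $T$, and the ratios of its
Chow coordinates have size $O(\Lambda)$. Indeed, evaluate the Chow form at
$r+1$ general hyperplanes of $\Aff_k^M$. The moving part of the resulting
divisor is the projection of a linear section of the closure of $Y$ over
$k$, so it has degree $O(\Lambda)$. Let $Q$ be a common denominator for the
values, at this $F$-point, of the coefficients and of a set of generators
of $k[T]$. We obtain a morphism $\{Q\neq0\}\to T$. The pullback of the
universal subvariety is flat and has the same generic fiber as $Y$. So it
equals $Y$ over $\{Q\neq0\}$.
\end{proof}

The last lemma is the main count. It says that functions with independent
poles along the divisors $W_j$ can be used to construct an equation.

\begin{lemma}
\label{lem:count}
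Suppose that $\hhat(R)>0$. For every $C_1\geq1$ there is a $C_2$ with the
following property. Let $\ell\geq1$, $\Delta\geq1$, and
$m_1=\lceil e^{C_1\ell}\rceil$. Let $Y$ be a system, and let $\Sigma$ be a
set of points $x\in\calZ(e^{-C_2\ell},\Delta)\cap U$ with $\nabla x\in Y$.
Let $H\geq1$, and let $f_1,\dots,f_{H+T}\in K(Y)$ satisfy the following
conditions, for some $n\geq0$ and $0\leq m_0,\lambda_0\leq m_1$.
\begin{enumerate}
\item[i.] On $\Sigma$, the functions $f_1,\dots,f_H$ have type
$(m_0,n,\lambda_0)$, and the others have type $(m_0,n,m_1)$.
\item[ii.] The functions $f_1,\dots,f_H$ are linearly independent over $F$,
and there is a nonzero $Q_0\in\calR_{m_1}$ with
$Q_0f_\sigma\in\calR_{m_1}f_1+\dots+\calR_{m_1}f_H$ for all $\sigma$.
\item[iii.] For each $\sigma>H$ there is an index $0\leq j(\sigma)\leq\ell$
such that, in every relation $c_1f_1+\dots+c_\sigma f_\sigma=0$ with
coefficients in $K[U]$, the coefficient $c_\sigma$ vanishes on
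$W_{j(\sigma)}$.
\end{enumerate}
If $T\geq C_2H(n\Delta+\lambda_0+\ell)$, then there is a nonzero function
$\sum c_\sigma f_\sigma$, whose coefficients $c_\sigma\in K[U]$ have size at
most $e^{C_2\ell}$, that vanishes at $\nabla x$ for all $x\in\Sigma$.
\end{lemma}

\begin{proof}
In this proof, constants may depend on $C_1$. By \eqref{eq:Wj}, we may
choose integers $s\leq C\ell$ and $\nu$ with
$$d^s\geq m_1,\qquad \nu\geq m_1,\qquad d^{sN}/C\leq\nu\leq d^{sN},$$
and $h(\phi^s_*W_j)\geq\nu$ for all $j\leq\ell$. Put $m=\nu d^s+\nu$. Then
$\log m\leq C\ell$ and $m^N\leq C\nu^{N+1}$.

We first find many functions that are independent on $W_j$. Let
$y_1,\dots,y_N$ be general $k$-linear combinations of the $z_a^{(s)}$. They
define a rational map from the closure of $W_j$ over $k$ to $\Aff_k^N$, of
degree $h(\phi^s_*W_j)\geq\nu$. Let $\zeta$ be a general $k$-linear
combination of the $z_a$ and of fixed generators of $\calO$. Then $\zeta$
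separates the points of the generic fiber of this map. Hence the functions
$$q_s^\nu\zeta^by^\beta\in\calR_m,\qquad 0\leq b<\nu,\quad|\beta|\leq\nu,$$
are linearly independent over $k$ on $W_j$. Let $\calC_j$ be their span.
Its elements have type $(m,0,C\nu)$, and
$$\dim_k\calC_j\geq\nu^{N+1}/N!\geq m^N/C.$$

Choose an integer $\lambda\leq C\nu$ such that the elements of
$\calC_{j(\sigma)}f_\sigma$, for $\sigma>H$, have type $(m+m_0,n,\lambda)$.
Let $\calC$ be the space of combinations of the basis in
Lemma~\ref{lem:basis} with coefficients in $\calO_\lambda$, and put
$$S=\sum_{\sigma\leq H}\calC f_\sigma+
\sum_{\sigma>H}\calC_{j(\sigma)}f_\sigma .$$
This sum is direct, by (iii) applied to the last nonzero term of a
relation, and by (ii). Since $\rho(m)\leq Cm^N$, we get
\begin{equation}
\label{eq:lower}
\dim_kS\geq H\rho(m)\kappa\lambda-CHm^N+Tm^N/C.
\end{equation}

All elements of $S$ have type $(m+m_0,n,\lambda+\lambda_0+C\ell)$. If $C_2$
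is large, then $(m+m_0)\hhat(x)\leq1$ on $\Sigma$. So by \eqref{eq:theta},
Lemma~\ref{lem:siegel} applies to the evaluations at the points $\nabla x$,
with
$$\mu=\kappa\lambda+C(n\Delta+\lambda_0+\ell).$$
By (ii), $\dim_KKS\leq H\rho(m+m_1)$. Moreover, since $m_1\nu\leq m$,
$$\bigl(\rho(m+m_1)-\rho(m)\bigr)\kappa\lambda\leq Cm_1m^{N-1}\nu
\leq Cm^N.$$
Hence the common kernel of the evaluations has codimension at most
$$H\rho(m)\kappa\lambda+CHm^N(n\Delta+\lambda_0+\ell).$$
If $C_2$ is large, this is smaller than the bound \eqref{eq:lower}. The
elements of $\calC$ and $\calC_j$ have size at most $e^{C\ell}$.
\end{proof}

\section{Proofs}
\label{sect:pfs}

The following proposition is the inductive step for Theorem~A.

\begin{prop}
\label{prop:cut}
Suppose that $\hhat(R)>0$. For every $b$ there is a constant $A_1$ with the
following property. Let $\Delta\geq1$ and $\ell\geq A_1\Delta$. Suppose
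that $Y$ and $Y'=\phi^{\ell*}Y$ are both systems, of degree at most $b$ and
size at most $d^{\ell/8}$. Then there is a polynomial $P(z,u)$, of size at
most $e^{A_1\ell}$ and of degree at most $A_1$ in $u$, that is nonzero on
$Y'$ and vanishes at every point $\nabla x\in Y'$ with
$x\in\calZ(e^{-A_1\ell},\Delta)\cap U$.
\end{prop}

\begin{proof}
Constants may now depend on $b$. In Step~1 we choose an integer $n$
depending only on $b$. The constants denoted by $C$ do not depend on $n$,
and $A_1$ is chosen last, so that $\ell$ is large in terms of $n$.

Let $\Sigma$ be the Galois-stable set of points $x$ in the statement. We
may discard from $\Sigma$ the zeros of a nonzero polynomial function on $U$
of size at most $e^{C\ell}$, since $P$ can be multiplied by it at the end.
So we assume that all points of $\Sigma$ are $\ell$-regular. Then
$\nabla\phi^\ell(x)\in Y$ for $x\in\Sigma$.

Let $r$ be the rank of $Y$, and apply Lemma~\ref{lem:family} to $Y$ with
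$2n$ in place of $n$. If $Q$ vanishes on $V_i$, then
$h(V_i)\leq CC_{b,2n}d^{\ell/8}$. By \eqref{eq:Vi}, this happens for at most
$\ell/4$ indices $i\in\{1,\dots,\ell\}$. For each of the other indices, let
$s_i$ be a uniformizer of the local ring of $X$ along $V_i$. Call $i$
{\em tangent} if $\partial s_i$ vanishes on the whole fiber of $Y$ over the
generic point of $V_i$, and {\em transverse} otherwise. There are at least
$\ell/2$ transverse indices or at least $\ell/4$ tangent ones. Step~1
treats the first case, and Steps~2--5 treat the second.

\medskip\noindent{\em Step 1: Many transverse indices.}
Let $i$ be transverse, and put $j=\ell-i$. Choose a component of the fiber
of $Y$ over the generic point of $V_i$ on which $\partial s_i\neq0$. Choose
a set $I_j$ of $r$ indices $a$ such that the $u_a$ are algebraically
independent on this component.

Let $W$ be a component of $W_j$, so that $\phi^\ell(W)=V_i$. Pull $Y$ back
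by $\phi^\ell$ to the local ring of $X$ along $W$. By
Lemma~\ref{lem:family}.a, the result is flat with reduced special fiber.
Its function field is $K(Y')$. A component of the special fiber lying over
the chosen component therefore defines a valuation $v_W$ of $K(Y')$
extending $\ord_W$, with the following properties:
\begin{itemize}
\item all $u^{(\ell)}_a$ are integral, and those with $a\in I_j$ have
algebraically independent residues over $K(W)$;
\item $\partial(s_i\circ\phi^\ell)$ is a unit.
\end{itemize}
By our choice of $z_0$, all the $q_{j'}$ are units at $v_W$ as well.

If $j<j'\leq\ell$, then $\phi^{\ell-j'}$ is \'etale at the generic point of
$V_{j'-j}$, by \eqref{eq:last}. So each $u^{(j')}_a$ is a combination of $1$
and the $u_{a'}^{(\ell)}$ with coefficients regular along $W$, and it is
integral at $v_W$. On the other hand, $s_i\circ\phi^i$ vanishes to order at
least two along $V$. So the unit $\partial(s_i\circ\phi^\ell)$ is a
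combination of $1$ and the $u_a^{(j)}$ with coefficients that vanish along
$W$. Thus some $u^{(j)}_a$ has a pole at $v_W$. Let $\eta_j$ be a general
$k$-linear combination of the $u_a^{(j)}$. It has a pole at $v_W$ for every
component $W$ of $W_j$.

We apply Lemma~\ref{lem:count} on $Y'$. Let $f_1,\dots,f_H$ be the
functions
$$q_\ell^{4n}(u^{(\ell)})^\beta,\qquad u^\beta\in\calB_{2n}.$$
Let the remaining $f_\sigma$ be the functions
$$q_j^{2n}q_\ell^{2n}\,\eta_j^a\,(u^{(\ell)})^\beta,$$
where $\ell-j$ is transverse, $1\leq a\leq n$, and $\beta$ is supported on
$I_j$ with $|\beta|\leq n$. Order them by decreasing $j$, and then by
increasing $a$. All the $f_\sigma$ are polynomials, of degree at most $2n$
in $u$.

By \eqref{eq:types}, the first $H$ functions have type $(4nd^\ell,2n,4n)$,
and the others have type $(4nd^\ell,2n,4n+2nd^\ell)$. The first $H$ are
independent over $F$, because $Y'$ is the full pullback of $Y$. By Cramer's
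rule, $\eta_j$ is a combination of $1,u^{(\ell)}_1,\dots,u^{(\ell)}_N$ with
coefficients of size at most $e^{C\ell}$. By Lemma~\ref{lem:family}.b, all
the $f_\sigma$ are then combinations of $f_1,\dots,f_H$ with a common
denominator, where numerators and denominator have degree at most
$e^{C\ell}$ times a constant depending on $n$. As $\ell$ is large in terms
of $n$, conditions (i) and (ii) hold with a $C_1$ that does not depend
on $n$.

To check (iii), take a relation ending with a function that has parameters
$j$ and $a$. Divide it by $\eta_j^a$, and reduce at $v_W$, where $W$ is a
component of $W_j$. Only the terms with the same $j$ and $a$ survive. Their
monomials $(u^{(\ell)})^\beta$ have independent residues over $K(W)$, so all
their coefficients vanish on $W$. This proves (iii).

By the standard bound for Hilbert functions \cite{Cha},
$$H\leq b\binom{2n+r}{r}\leq 2^Nb\binom{n+r}{r},
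\qquad\text{while}\qquad
T\geq\frac{\ell n}{2}\binom{n+r}{r}.$$
So Lemma~\ref{lem:count} applies as soon as
$\ell n\geq C(n\Delta+\ell)$. This holds if $n\geq2C$ and
$\ell\geq2C\Delta$. We fix $n$ accordingly, and the lemma gives $P$.

\medskip\noindent{\em Step 2: The linear equations of $Y$ have bounded
degree.}
From now on we assume that there are at least $\ell/4$ tangent indices. Let
$\calN\subseteq\Omega_{F/k}$ be the space of forms that vanish on $Y$, and
let $p=\dim_F\calN$. Let $\Omega_i$ be the module of differentials over $k$
of the local ring along $V_i$. By Lemma~\ref{lem:family}.b, applied to
$\calB_1$,
\begin{equation}
\label{eq:tangent}
ds_i\in\calN+s_i\Omega_i\qquad\text{for every tangent } i.
\end{equation}
In particular $p\geq1$.

Let $\pi_I\in F$ be the Pl\"ucker coordinates of $\calN$ in the basis
$dt,dz_1,\dots,dz_N$, and put
$$\hgt(\calN)=\sum_W\max_I(-\ord_W\pi_I)\deg W,$$
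where $W$ runs over the prime divisors of $X$. Composing the coordinates
with $\phi$ multiplies this height by $d$, and the Jacobian matrix of
$\phi$ changes it by a bounded amount. So
$\hgt(\phi^*\calN)\geq d\hgt(\calN)-C$, and the same holds for every
subspace. Iterating, we get
$$\hgt(\phi^{\ell*}\calN)\geq d^\ell(\hgt(\calN)-C).$$
But $\phi^{\ell*}\calN$ is the space of forms that vanish on $Y'$. By
Lemma~\ref{lem:family}, applied to $Y'$ in degree one, its height is at
most $Cd^{\ell/8}$. Hence $\hgt(\calN)\leq C$. Clearing the denominators of
an echelon basis, we find that $\calN$ is spanned over $F$ by
$\calN\cap\calD$, where
$$\calD=\calR_C\,dt+\calR_C\,dz_1+\dots+\calR_C\,dz_N .$$

\medskip\noindent{\em Step 3: These equations have height $O(\Delta)$.}
Fix a $K$-basis of $\calD$ consisting of monomial forms. Let
$\calD_0\subseteq\calD$ be the subspace that vanishes at
$\nabla\phi^\ell(x)$ for all $x\in\Sigma$. It contains $\calN\cap\calD$.
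Over $\Kbar$, it is cut out by at most $\dim\calD$ of these evaluations.
Each evaluation is a linear form of height at most $C\Delta$, by
\eqref{eq:theta}, \eqref{eq:types}, and the bound
$\hhat(\phi^\ell(x))\leq1$. By Cramer's rule, $\calD_0$ has a basis with
coordinates in $\calO_{C\Delta}$.

If an element of this basis is not in $\calN$, then its pullback by
$\phi^\ell$ is nonzero on $Y'$. Clearing denominators gives $P$. So we may
assume that $\calD_0\subseteq\calN$. Then $\calN$ has an $F$-basis
$\alpha_1,\dots,\alpha_p\in\calD$ with coordinates in $\calO_{C\Delta}$.

\medskip\noindent{\em Step 4: A first integral.}
Here we follow \cite{Jou,Ghy}. Let $\calX$ be a resolution of the closure
of $X$ in $B\times\PP^M$, and let $\calV_i\subseteq\calX$ be the prime
divisor corresponding to $V_i$. The form
$\alpha=\alpha_1\wedge\dots\wedge\alpha_p$ is a section of
$\Omega^p_{\calX}(\Theta)$, where $\Theta$ is the pullback of
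$C\{z_0=0\}+\lceil C\Delta\rceil E$. Pushing forward to $B$ shows that
$$h^0(\calX,\Omega^{p+1}_\calX(\Theta))\leq C\Delta .$$

Consider rational $1$-forms $\xi$ on $\calX$ that are locally the sum of a
regular form and $\sum c_i\,d\log\sigma_i$. Here $i$ runs over the tangent
indices, the residues $c_i$ lie in $k$, and $\sigma_i$ is a local equation
of $\calV_i$. Such a form exists whenever $\sum c_i[\calV_i]=0$ in
$H^1(\calX,\Omega^1_\calX)$. The form $d\xi$ is regular on $\calX$. By
\eqref{eq:tangent}, the form $\xi\wedge\alpha$ has no pole along any
$\calV_i$, so it is a section of $\Omega_\calX^{p+1}(\Theta)$. Therefore
the forms $\xi$ with $d\xi=0$ and $\xi\wedge\alpha=0$ have residue vectors
that span a space of dimension at least
$$\ell/4-h^1(\calX,\Omega^1_\calX)-h^0(\calX,\Omega^2_\calX)-C\Delta
\geq N+2 .$$
These forms lie in $\calN$.

Choose such forms $\xi_1,\dots,\xi_{N+2}$, and tangent indices
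$i_1,\dots,i_{N+2}$, so that the residues of the $\xi_a$ along the
$\calV_{i_{a'}}$ form the identity matrix. Since
$\dim_F\Omega_{F/k}=N+1$, there is an $a_0$ for which
$\xi_1,\dots,\xi_{a_0-1}$ are independent over $F$ and
$$\xi_{a_0}=\sum_{a<a_0}g_a\xi_a,\qquad g_a\in F.$$
Differentiating gives $\sum dg_a\wedge\xi_a=0$. By Cartan's lemma, each
$dg_a$ lies in the span of $\xi_1,\dots,\xi_{a_0-1}$, and hence in $\calN$.
Along $V_i$, where $i=i_{a_0}$, the form $\xi_{a_0}$ has a pole and the
earlier forms do not. So one of the coefficients, say $g$, has a pole along
$V_i$. By \eqref{eq:Vi} and Cramer's rule, $g$ has size at most
$e^{C\ell}$.

\medskip\noindent{\em Step 5: Conclusion.}
Put $f=g\circ\phi^\ell$. It has size at most $e^{C\ell}$, it has a pole
along every component of $W_{\ell-i}$, and $\partial f$ vanishes on $Y'$.
Discard from $\Sigma$ the zeros of a denominator of $f$. For $x\in\Sigma$
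we then have $\partial(f(x))=0$, so $f(x)\in k$. Thus all powers of $f$
have type $(0,0,0)$ on $\Sigma$. The functions $1,f,f^2,\dots,f^{\ell^2}$
satisfy the hypotheses of Lemma~\ref{lem:count}, with $H=1$ and $T=\ell^2$.
The lemma gives a nonzero element of $F$, of size at most $e^{C\ell}$, that
vanishes on $\Sigma$. Clearing its denominator gives $P$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
We prove the following statement by descending induction on $r$.
\begin{enumerate}
\item[$(*_r)$] There is an integer $A$ such that, for every $\Delta\geq1$,
there are at most $A$ systems of rank at most $r$, degree at most $A$, and
size at most $e^{A\Delta}$, and a nonzero polynomial function $Q$ on $U$ of
size at most $e^{A\Delta}$, with this property: if
$x\in\calZ(e^{-A\Delta},\Delta)\cap U$ and $Q(x)\neq0$, then $\nabla x$ lies
on one of the systems.
\end{enumerate}
The single system $J$ gives $(*_N)$. In $(*_{-1})$ there are no systems, so
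the theorem follows, with the hypersurface $z_0Q=0$.

Assume $(*_r)$, with $r\geq0$. Constants may now depend on its constant
$A$. Let $A_1$ be given by Proposition~\ref{prop:cut} for $b=A$. Choose
$\ell\leq C\Delta$ with $\ell\geq A_1\Delta$ and
$d^{\ell/8}\geq e^{A\Delta}$. Let $x\in\calZ(e^{-A'\Delta},\Delta)\cap U$,
with $A'$ large, and put $x_a=\phi^{a\ell}(x)$ for $0\leq a\leq A$. Since
$K(x_a)\subseteq K(x)$, each $x_a$ lies in $\calZ(e^{-A\Delta},\Delta)$ and
in $\calZ(e^{-A_1\ell},\Delta)$. Outside the zeros of a polynomial of size
at most $e^{C\Delta}$, the point $x$ is $A\ell$-regular, and each
$\nabla x_a$ lies on one of the systems of $(*_r)$, say $Y_a$. There are
boundedly many possible sequences $(Y_0,\dots,Y_A)$. Fix one.

We claim that, for some $a$, the point $\nabla x_a$ lies on a closed set
$Z\subseteq J$ that depends only on the sequence, has size at most
$e^{C\Delta}$, and has a generic fiber of dimension less than $r$ and total
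degree at most $C$. If some $Y_a$ has rank less than $r$, take $Z=Y_a$. If
$Y_a\not\subseteq\phi^{\ell*}Y_{a+1}$ for some $a$, take
$Z=Y_a\cap\phi^{\ell*}Y_{a+1}$. Otherwise each $Y_a$ is a component of
$\phi^{\ell*}Y_{a+1}$. Then the degrees of $Y_0,\dots,Y_A$ form a
nondecreasing sequence in $\{1,\dots,A\}$, so two consecutive ones are
equal. For that $a$ we have $Y_a=\phi^{\ell*}Y_{a+1}$, and we take
$Z=Y_a\cap\{P=0\}$, with $P$ given by Proposition~\ref{prop:cut}. This
proves the claim.

The components of $Z$ that do not dominate $U$ lie over the zeros of a
nonzero polynomial function of size at most $e^{C\Delta}$. The other
components are boundedly many systems of rank less than $r$. Pulling back
by $\phi^{a\ell}$, and taking the union over all sequences, gives
$(*_{r-1})$.
\end{proof}

To prove Theorem~B, we show that a field of small gonality generated by a
small point has root discriminant $O(\log\gamma)$, unless the point moves
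in a family of small points to which Theorem~A applies directly.

\begin{proof}[Proof of Theorem~B]
We will choose integers $A_2$, $A_3$, and $A$, in this order. Put
$$\gamma_1=\gamma^M,\qquad m=\gamma^{A_3},$$
and let $j$ be the least integer with $d^j\geq\gamma^{A_2}$. Let
$x\in U(\Kbar)$ have $\hhat(x)\leq\gamma^{-A}$. Put $K'=K(x)$ and
$D=[K':K]$, and let $\psi\in K'$ be nonconstant of degree at most $\gamma$.
Let $S$ consist of the elements $\psi^iP(x)$, where $0\leq i\leq D/\gamma$
and $P$ runs over the basis of $\calR_m$ in Lemma~\ref{lem:basis}. Then
$$\sum_w\max_{f\in S}\log|f|_w\leq D(1+m\hhat(x)+C\log2m).$$
If $\dim_KKS>D/2$, then $\delta(x)\leq CA_3\log\gamma$ by
Lemma~\ref{lem:disc}. By Theorem~A, all such $x$ lie on one hypersurface of
degree $\gamma^{O(1)}$. So assume that $\dim_KKS\leq D/2$.

After a general $k$-linear change of $z_1,\dots,z_M$, which affects none of
our constants, each coordinate $x_a$ of $x$ generates $K'$ over $K$. As
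$1,x_a,\dots,x_a^m\in KS$, we have $D>m$.

\medskip\noindent{\em A curve through $(x,\psi)$.}
Let $n_0=\lceil D/(2\gamma)\rceil-1$. There are more than $D/2$ monomials
$x_a^b\psi^i$ with $b\leq\gamma$ and $i\leq n_0$, and they lie in $KS$. So
there is an irreducible $P_a\in K[Z,\Psi]$, of bidegree
$(m_a,n_a)\leq(\gamma,n_0)$, with $P_a(x_a,\psi)=0$. We have $n_a\geq1$
because $D>\gamma$. We have $m_a\geq1$ because
$[K(\psi):K]\geq D/\gamma>n_0$.

We claim that $n_a\leq D/m$. Otherwise the monomials $x_a^b\psi^i$ with
$b\leq D/(2n_a)$ and $i<n_a$ lie in $KS$. There are more than $D/2$ of them,
so they satisfy a relation. This relation is coprime to $P_a$, since it has
smaller degree in $\Psi$. By B\'ezout's theorem on $\PP^1\times\PP^1$, the
two polynomials have at most $m_a(n_a-1)+D/2<D$ common zeros. But both
vanish at the $D$ conjugates of $(x_a,\psi)$. This proves the claim.

The $M$ equations $P_a(z_a,\Psi)=0$ in $\Aff^{M+1}_K$ define a set with
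finite fibers over the $\Psi$-line. Let $\Gamma$ be an irreducible component
through $(x,\psi)$. It is a curve over $K$, on which $\Psi$ is nonconstant
of degree at most $\gamma_1$, and each $z_a$ has degree at most
$\gamma_1D/m$. The closed point $(x,\psi)$ has degree $D$. Hence
\begin{equation}
\label{eq:vanish}
\text{a function on $\Gamma$ of degree less than $D$ that vanishes at
$(x,\psi)$ is zero.}
\end{equation}
If $A_3$ is large, this applies to the equations of $U$, so
$\Gamma\subseteq U\times\Aff^1$.

Let $k^*$ be an algebraic closure of $k(\Psi)$, and put $K^*=k^*(B)$. The
generic point of $\Gamma$ gives a point $x^*$ of $U$, of degree at most
$\gamma_1$ over $K^*$. We measure its height and discriminant over the
function field $K^*/k^*$.

\medskip\noindent{\em The point $x^*$ is small.}
Let $y$ be a ratio of two coordinates of $\Phi^j$, with denominator nonzero
at $x$. Then $h(y(x))\leq d^j\hhat(x)+C\leq C$. On $\Gamma$, the function
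$y$ has degree at most $n'=\lceil Md^j\gamma_1D/m\rceil$. We choose $A_3$ so
large that $4\gamma_1n'<D$.

On $\Gamma$, the functions $y$ and $\Psi$ satisfy a relation of bidegree at
most $(\gamma_1,n')$. So the $\nu=(2\gamma_1+1)(2n'+1)$ monomials in $y(x)$
and $\psi$ of bidegree at most $(2\gamma_1,2n')$ span a $K$-space of
dimension at most $3\nu/4$. By Lemma~\ref{lem:siegel}, their combinations
with coefficients in $\calO_\lambda$ form a $k$-subspace of $K'$ of
dimension at most $\frac34\nu(\kappa\lambda+C\gamma_1)$. For a suitable
$\lambda\leq C\gamma_1$, this is less than $\nu\dim_k\calO_\lambda$. Hence a
nonzero polynomial of this bidegree, with coefficients in $\calO_\lambda$,
vanishes at $(y(x),\psi)$.

As a function on $\Gamma$, this polynomial has degree at most
$4\gamma_1n'$. By \eqref{eq:vanish} it is zero. So $y(x^*)$ is a root of a
nonzero polynomial over $K^*$ of height at most $\kappa\lambda$, and
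$h(y(x^*))\leq C\gamma_1$ by Gauss's lemma. Letting the numerator of $y$
vary, we obtain
$$\hhat(x^*)=d^{-j}\hhat(\phi^j(x^*))\leq C\gamma^{M-A_2}.$$

The values at $x^*$ of the elements of $\calR_{\gamma_1}$ span $K^*(x^*)$.
So if $A_2$ is large, Lemmas~\ref{lem:basis} and~\ref{lem:disc} give
$\delta(x^*)\leq C\log\gamma$. By Theorem~A over $K^*$, for $A_2$ large, the
set of all points satisfying these two bounds lies on a hypersurface over
$K^*$ of degree at most $\gamma^C$. The space of sections of that degree
vanishing on this set is stable under $\Aut(k^*/k)$, whose fixed field in
$K^*$ is $K$. So it contains a nonzero section defined over $K$, which we
may choose independently of $x$. This section vanishes at $x^*$, hence on
$\Gamma$, and hence at $x$.

The union of the two hypersurfaces we have found and $\{z_0=0\}$ has degree
at most $\gamma^A$, if $A$ is large.
\end{proof}

The next proposition needs no hypothesis on the critical height. It shows
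that \eqref{eq:single} is sharp, since
$\gon(K(x))\leq[K(x):K]\gon(K)$.

\begin{prop}
\label{prop:sharp}
For every $n\geq1$ there is a point $x\in X(\Kbar)$ of degree
$d^{nN}\deg X$ over $K$ with
$$\omega(x)\geq d^n,\qquad\hhat(x)\leq Cd^{-n},\qquad
\delta(x)\leq C+Cn\,\hhat(R).$$
\end{prop}

\begin{proof}
Choose a nonempty open set $B^\circ\subseteq B$ such that the closure
$\calX^\circ$ of $X$ in $B^\circ\times\PP^M$ is normal, and $\phi$ extends to
a finite endomorphism of $\calX^\circ$ whose ramification divisor is the
closure $\overline R$ of $R$. Fix a very ample class on $B\times\PP^M$ that
has degree one on the fibers $\PP^M$. Let $\Gamma_0\subseteq\calX^\circ$ be
cut out by $N$ general members of this class. By Bertini's theorem, the
curves $\Gamma_i=\phi^{-i}(\Gamma_0)$, for $i\leq n$, are smooth and
irreducible, avoid the singular locus, and are not contained in
$\overline R$. The genus and height of $\Gamma_0$ are bounded independently
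of $n$. Let $x$ be a geometric generic point of $\Gamma_n$. It has the stated
degree and height.

By the projection formula and \eqref{eq:divht}, the ramification divisor of
$\Gamma_i\to\Gamma_{i-1}$ has degree
$$\overline R\cdot\Gamma_i=\phi^i_*\overline R\cdot\Gamma_0
\leq h(\phi^i_*R)+C\deg\phi^i_*R\leq d^{iN}\bigl(\hhat(R)+Cd^{-i}\bigr).$$
Divide by the degree $d^{iN}\deg X$ of $\Gamma_i$ over $B^\circ$, and sum
over $i$. Each place outside $B^\circ$ contributes less than $1$ to
$\delta(x)$, so we obtain the bound for $\delta(x)$.

Finally, the conjugates of $x$ are the common zeros of $N$ elements of
$\calR_{d^n}$. If they lie on a hypersurface of degree $m$, intersect it
with $N-1$ general combinations of these elements. B\'ezout's theorem gives
$d^{nN}\leq m\,d^{n(N-1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~C]
Part (b) follows from Proposition~\ref{prop:sharp}, whose proof does not
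require $k$ to be uncountable.

For (a), the Zariski closure of $\calZ(\eps,\Delta)$ is the same set $Z$ for
all sufficiently small $\eps$. Since $\phi$ maps $\calZ(\eps/d,\Delta)$ into
$\calZ(\eps,\Delta)$, we have $\phi(Z)\subseteq Z$. So for some $n$, the set
$Z'=\phi^n(Z)$ satisfies $\phi(Z')=Z'$, and $\phi$ permutes its geometric
components. Moreover, $\calZ(\eps',\Delta)\cap Z'$ is dense in $Z'$ for
every $\eps'>0$.

Let $X_1$ be the normalization of a component of positive dimension,
defined over a finite extension $K_1$ of $K$. The return map and the
pullback of $L$ make $X_1$ a polarized dynamical system over $K_1$. Passing
from $K$ to $K_1$ multiplies heights by $[K_1:K]$, and root discriminants by
at most $[K_1:K]$. Normalization is an isomorphism on a dense open set. So
$X_1$ has dense sets of points of arbitrarily small height and uniformly
bounded root discriminant. By Theorem~A, its critical height is zero. The
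last assertion of (a) holds because $\phi^n$ is finite.
\end{proof}

\begin{remark}
\label{rem:dimone}
If $x$ has degree $D$ over $K$, then the values at $x$ of $\calR_D$ span
$K(x)$. Lemmas~\ref{lem:basis} and~\ref{lem:disc} therefore give
$\delta(x)\leq C\log2D$ whenever $\hhat(x)\leq1/D$. On $\PP^1$, the quantity
$\omega(x)$ is comparable to $D$. So if $\phi$ is neither isotrivial nor
flexible Latt\`es, then \eqref{eq:single} shows that $\delta(x)$ is
comparable to $\log D$ for all such $x$ of large degree. The genus of $K(x)$
is then comparable to $D\log D$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Bak}
M.~Baker, \emph{A finiteness theorem for canonical heights attached to
rational maps over function fields}, J. Reine Angew. Math. \textbf{626}
(2009), 205--233.

\bibitem{Ben}
R.~L. Benedetto, \emph{Heights and preperiodic points of polynomials over
function fields}, Int. Math. Res. Not. (2005), no.~62, 3855--3866.

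\bibitem{CS}
G.~Call and J.~H. Silverman, \emph{Canonical heights on varieties with
morphisms}, Compositio Math. \textbf{89} (1993), 163--205.

\bibitem{Cha}
M.~Chardin, \emph{Une majoration de la fonction de Hilbert et ses
cons\'equences pour l'interpolation alg\'ebrique}, Bull. Soc. Math. France
\textbf{117} (1989), 305--318.

\bibitem{CH}
Z.~Chatzidakis and E.~Hrushovski, \emph{Difference fields and descent in
algebraic dynamics, I}, J. Inst. Math. Jussieu \textbf{7} (2008), 653--686.

\bibitem{DeM}
L.~DeMarco, \emph{Bifurcations, intersections, and heights}, Algebra Number
Theory \textbf{10} (2016), 1031--1056.

\bibitem{DP}
J.~R. Doyle and B.~Poonen, \emph{Gonality of dynatomic curves and strong
uniform boundedness of preperiodic points}, Compos. Math. \textbf{156}
(2020), 733--743.

\bibitem{GV}
T.~Gauthier and G.~Vigny, \emph{The geometric dynamical Northcott and
Bogomolov properties}, arXiv:1912.07907.

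\bibitem{Ghy}
\'E.~Ghys, \emph{\`A propos d'un th\'eor\`eme de J.-P. Jouanolou concernant
les feuilles ferm\'ees des feuilletages holomorphes}, Rend. Circ. Mat.
Palermo (2) \textbf{49} (2000), 175--180.

\bibitem{Gub}
W.~Gubler, \emph{Local and canonical heights of subvarieties}, Ann. Sc.
Norm. Super. Pisa Cl. Sci. (5) \textbf{2} (2003), 711--760.

\bibitem{JX}
Z.~Ji and J.~Xie, \emph{Genus and gonality of small curves, dynamical
uniform boundedness, and bifurcation}, arXiv:2607.12561.

\bibitem{Jou}
J.-P. Jouanolou, \emph{Hypersurfaces solutions d'une \'equation de Pfaff
analytique}, Math. Ann. \textbf{232} (1978), 239--245.

\bibitem{Loo}
N.~R. Looper, \emph{Arakelov--Green's functions for dynamical systems on
projective varieties}, arXiv:2404.06981.

\bibitem{LY}
N.~Looper and J.~W. Yap, \emph{Uniform boundedness of small points on
abelian varieties over function fields}, arXiv:2603.23396.

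\bibitem{McM}
C.~McMullen, \emph{Families of rational maps and iterative root-finding
algorithms}, Ann. of Math. (2) \textbf{125} (1987), 467--493.

\bibitem{Mor}
P.~Morton, \emph{On certain algebraic curves related to polynomial maps},
Compositio Math. \textbf{103} (1996), 319--350.

\bibitem{Voj}
P.~Vojta, \emph{On algebraic points on curves}, Compositio Math.
\textbf{78} (1991), 29--36.

\bibitem{Zha}
S.~Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom.
\textbf{4} (1995), 281--300.

\bibitem{YZ}
Y.~Zhang, \emph{Gap for geometric canonical height functions},
arXiv:2307.08561.

\end{thebibliography}

\end{document}
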